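\documentclass[a4paper, 12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bk}{\mathbf k}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ga}{\Gamma}
\newcommand{\ot}{\otimes}
\newcommand{\ti}{\widetilde}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\End}{End}
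\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Centralisers in free group algebras via Leavitt modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, the centraliser of a nonscalar element of the group algebra of a free group is a polynomial ring or a Laurent polynomial ring in one variable.
This extends Bergman's centraliser theorem from free monoids to free groups.
The proof attaches to the element a module over the Leavitt algebra and, following Brothier and Wijesena, passes to its smallest complete submodule.
We also obtain results on commuting elements in the group algebras of certain hyperbolic groups.
\end{abstract}

\maketitle

\section*{Introduction}

Bergman proved in 1969 that the centraliser of a nonscalar element of a free associative algebra over a field $\bk$ is a polynomial ring in one variable \cite{Bergman69}.
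His proof has two halves.
The first shows that the centraliser is the coordinate ring of a nonsingular curve.
The second uses an extremal periodic word to map the centraliser nontrivially to $\bk[t]$, which forces the curve to be rational.
It is natural to ask for the same theorem in the group algebra of a free group, where cancellation defeats the second half.
Miasnikov proved that centralisers in this algebra are still coordinate rings of nonsingular curves \cite{Miasnikov18}, see also \cite{Bergman78}.
To our knowledge, it has remained open whether these curves can have positive genus.
We show that they cannot, and we determine all the centralisers.

\begin{letterthm}\label{letterthm:free}(Theorem \ref{theo:free})
Let $\bk$ be any field, $F$ a free group, and $C$ the centraliser of an element $u\in\bk F\setminus\bk$.
\begin{enumerate}
\item If $u$ is supported in a cyclic subgroup, then $C=\bk[g,g^{-1}]$ for some $g\in F$.
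\item Otherwise $C=\bk[v]$ for some $v\in\bk F$.
\end{enumerate}
\end{letterthm}

Our method comes from the representation theory of the Leavitt algebra $L$.
Brothier and Wijesena study an $L$-module by restricting it to the free algebra $A\subset L$ and extracting its \emph{smallest complete submodule} \cite{Brothier-Wijesena24}.
When it exists, this submodule is preserved by all endomorphisms and it determines the $L$-module. It is often finite-dimensional.
They use it to construct moduli spaces of irreducible representations.
We use it to turn a centraliser into a vector bundle.

Here is an outline, for $\bk$ algebraically closed and $F$ of rank $n$.
Let $u$ have augmentation zero.
The Fox derivatives make $M:=\bk(u)\ot_{\bk[u]}\bk F$ an $L$-module on which $C$ acts by endomorphisms.
For a suitable notion of completeness, $M$ has a smallest complete submodule $N$, which we call the \emph{core} of $u$.
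It is finite-dimensional over $\bk(u)$, so the fraction field of $C$ is the function field of a smooth projective curve $X$.
Lattices in $N$ then define vector bundles on $X$.

The main step is a vanishing theorem (Proposition \ref{prop:vanishing}).
Consider a lattice that the generators of $A$ preserve up to an error of rank one.
If its Euler characteristic is zero, then it has no cohomology at all, because a nonzero class would produce a smaller complete submodule.
We apply this twice: to show that $C$ is integrally closed, and to show that $X$ has genus zero.
The argument works for the free algebra with any set of linear polynomials of constant term one inverted.

\begin{letterthm}\label{letterthm:theta}(Theorem \ref{theo:theta})
Let $\bk$ be algebraically closed and let $0\in\Theta\subset\bk^n$.
Let $R$ be the subalgebra of $\bk\langle\!\langle x_1,\dots,x_n\rangle\!\rangle$ generated by the $x_i$ and the $(1-\sum_i\lambda_ix_i)^{-1}$ for $\lambda\in\Theta$.
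The centraliser in $R$ of any nonscalar element is a localisation of $\bk[v]$ for some $v\in R$.
\end{letterthm}

We then turn to other groups.
Theorem \ref{letterthm:free} rules out curves of positive genus for surface groups.

\begin{lettercor}(Corollary \ref{cor:surface})
Let $G$ be a fully residually free hyperbolic group, for instance the fundamental group of a closed orientable surface of genus at least two.
For any field $\bk$, every finitely generated commutative subalgebra of $\bk G$ is isomorphic to a subalgebra of $\bk[t,t^{-1}]$.
\end{lettercor}

A second argument, which uses the division algorithm of Avramidi and Delzant \cite{Avramidi-Delzant23} in place of the core, gives a stronger conclusion for groups acting with large displacement.

\begin{letterthm}\label{letterthm:hyp}(Corollary \ref{cor:hyp})
There is a constant $c_0$ with the following property.
Let $G$ act by isometries on a geodesic $\delta$-hyperbolic space so that each nontrivial element moves each point by more than $c_0\delta$, where $\delta>0$.
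If $\bk$ is algebraically closed, then every finitely generated commutative subalgebra of $\bk G$ is contained in $\bk[v]$ for some $v\in\bk G$ or in $\bk[g,g^{-1}]$ for some $g\in G$.
\end{letterthm}

The last section compares our arguments with earlier ones and records what we have borrowed.

\section{The main objects}

Algebras are unital and unadorned tensor products are over the field $\bk$.

\begin{center}
{\bf Until Section \ref{sec:free} the field $\bk$ is algebraically closed.}
\end{center}

\subsection{Algebras of power series}
Fix $n\geq1$ and consider the domain $\bk\langle\!\langle x_1,\dots,x_n\rangle\!\rangle$ of noncommutative power series.
Each series $r$ is uniquely of the form
$$r=\ve(r)+\sum_{i=1}^n(\partial_ir)x_i \quad\text{with } \ve(r)\in\bk.$$
The map $\ve$ is an algebra morphism and
\begin{equation}\label{eq:leibniz}
\partial_i(rs)=r\,\partial_is+\ve(s)\,\partial_ir.
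\end{equation}
The coefficients of $r$ are the constant terms of its iterated derivatives. This gives the following.

\begin{observation}\label{obs:zero}
A subspace of $\ker(\ve)$ that is stable under all the $\partial_i$ is zero.
\end{observation}

Fix a set $\Theta\subset\bk^n$ containing $0$ and put $y_\lambda:=(1-\sum_i\lambda_ix_i)^{-1}$ for $\lambda\in\Theta$.
Let $R$ be the algebra generated by the $x_i$ and the $y_\lambda$, and let $I:=R\cap\ker(\ve)$.

\begin{example}\label{ex:magnus}
If $\Theta=\{0\}$, then $R$ is the free algebra.
If $F$ is the free group on $g_1,\dots,g_n$, then the Magnus--Fox map $g_i\mapsto1-x_i$ embeds $\bk F$ in the power series algebra \cite{Fox53,Ara-Dicks07}.
Its image is the algebra $R$ for which $\Theta$ consists of $0$ and the standard basis of $\bk^n$.
The map $\ve$ is then the augmentation.
\end{example}

\subsection{Triangular modules and frames}
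As in \cite{Brothier-Wijesena24} we write $A$ for the free algebra on $e_1,\dots,e_n$ and $L$ for the Leavitt algebra, which has the extra generators $e_1^*,\dots,e_n^*$ and the relations $\sum_ie_ie_i^*=1$ and $e_i^*e_j=\delta_{i,j}$.
Both act on the right.

\begin{definition}
Let $E$ be a field containing $\bk$.
\begin{enumerate}
\item An $E\ot A$-module is \emph{of type $\lambda\in\Theta$} if it is one-dimensional over $E$ and each $e_i$ acts by $\lambda_i$.
\item It is \emph{triangular} if it has a finite composition series whose factors all have a type in $\Theta$. It is \emph{locally triangular} if it is a union of triangular submodules.
\item A \emph{frame} is a subspace $V\subset R$ that contains $1$, is stable under the $\partial_i$, and is triangular over $\bk$ when $e_i$ acts by $\partial_i$.
\end{enumerate}
\end{definition}

Triangular modules are closed under submodules, quotients and extensions.

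\begin{lemma}\label{lem:frame}
Every finite subset of $R$ lies in a frame. In particular, $\partial_iR\subset R$.
\end{lemma}

\begin{proof}
The spaces $\bk+\bk x_i$ and $\bk+\bk y_\lambda$ are frames since $\partial_iy_\lambda=\lambda_iy_\lambda$.
Let $U,V$ be frames. Then $U+V$ is a frame, and it remains to treat the span $UV$ of the products.
It contains $U$, and \eqref{eq:leibniz} shows that it is stable under the $\partial_i$.
By the same formula, the surjection $U\ot V\to UV/U$ intertwines $1\ot\partial_i$ with $\partial_i$.
Hence, $UV/U$ and $UV$ are triangular.
\end{proof}

\subsection{The Leavitt module of an element}
Fix $u\in R\setminus\bk$ and let $C$ be its centraliser in $R$.
Subtracting a scalar, we assume that $\ve(u)=0$.
Then $u$ is transcendental over $\bk$ and $R$ is a torsion-free left $\bk[u]$-module.
Define
$$M:=\bk(u)\ot_{\bk[u]}R\ \supset R \qquad\text{and}\qquad K:=\bk(u)\ot_{\bk[u]}C\ \supset C.$$
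Since $u$ is central in the domain $C$, the ring $K$ is a $\bk(u)$-algebra and a domain.
The space $M$ is a $(K,R)$-bimodule on which nonzero elements of $K$ act injectively.

The map $(r_i)_i\mapsto\sum_ir_ix_i$ is an isomorphism of left $R$-modules from $R^n$ to $I$, and $u$ kills $R/I$.
Hence, each $m\in M$ is uniquely of the form
$$m=\sum_{i=1}^n(m\cdot e_i)\,x_i\quad\text{with } m\cdot e_i\in M.$$
Together with $m\cdot e_i^*:=mx_i$ this defines an $L$-module structure on $M$ that commutes with $K$.
For $r\in I$ we have $r\cdot e_i=\partial_ir$.
Applying this to $br$ and using \eqref{eq:leibniz} we find that
\begin{equation}\label{eq:action}
r\cdot e_i=\partial_ir+\ve(r)\,b^{-1}\partial_ib\quad\text{for all } r\in R \text{ and } 0\neq b\in C\cap I.
\end{equation}
A subspace of $M$ is \emph{invariant} if it is stable under the maps $m\mapsto m\cdot e_i$.
The next lemma is a strong form of the nondegeneracy of \cite{Brothier-Wijesena24}.

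\begin{lemma}\label{lem:nondegenerate}
An invariant subspace $U\subset M$ of finite dimension over $\bk$ is zero.
\end{lemma}

\begin{proof}
Choose $0\neq q\in\bk[u]$ with $qU\subset I$.
Then $qU$ is invariant, and thus stable under the $\partial_i$.
We conclude by Observation \ref{obs:zero}.
\end{proof}

\section{Complete submodules and the core}

\subsection{Complete submodules}
In \cite{Brothier-Wijesena24} a submodule is complete when every vector is sent into it by all long enough words.
We adapt this notion to the presence of the inverses $y_\lambda$. For $\Theta=\{0\}$ the two notions agree.

\begin{definition}
A $\bk(u)\ot A$-submodule $W\subset M$ is \emph{complete} if $M/W$ is locally triangular over $\bk(u)$.
\end{definition}

\begin{proposition}\label{prop:core}
The following hold.
\begin{enumerate}
\item If $V$ is a frame containing $u$, then $\bk(u)V$ is a complete submodule.
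\item There is a smallest complete submodule $N\subset M$. It is nonzero and finite-dimensional over $\bk(u)$.
\item We have $KN\subset N$.
\item The ring $K$ is a commutative field of finite degree over $\bk(u)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Proof of (1).
Formula \eqref{eq:action} with $b=u$ shows that $\bk(u)V$ is invariant, and that $r\cdot e_i\equiv\partial_ir$ modulo $\bk(u)V$ for all $r\in R$.
Hence, for any frame $V'$, the image of $\bk(u)V'$ in $M/\bk(u)V$ is a quotient of the triangular module $\bk(u)\ot V'$.
These images cover $M/\bk(u)V$ by Lemma \ref{lem:frame}.

Proof of (2).
If $W,W'$ are complete, then so is $W\cap W'$ because $M/(W\cap W')$ embeds in $M/W\oplus M/W'$.
By (1) there is a complete submodule $N$ of least finite dimension, and it is thus contained in all the others.
If $N$ were zero, then $M$ would contain a submodule of some type $\lambda$.
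Any nonzero vector in it would span an invariant line over $\bk$, contradicting Lemma \ref{lem:nondegenerate}.

Proof of (3).
Let $f\in K$ and $W:=\{m\in M:\ fm\in N\}$.
Then $f$ embeds $M/W$ in $M/N$. Hence, $W$ is complete and contains $N$.

Proof of (4).
Since $N\neq0$, the domain $K$ embeds in $\End_{\bk(u)}(N)$.
It is thus a finite-dimensional division algebra over $\bk(u)$.
Such an algebra is commutative by Tsen's theorem, since $\bk$ is algebraically closed.
\end{proof}

We call $N$ the \emph{core} of $u$.

\begin{example}
Take $u=x_1x_2$ with $n=2$.
Then $1\cdot e_2=u^{-1}x_1$, $x_1\cdot e_1=1$ and $1\cdot e_1=x_1\cdot e_2=0$.
The core is the simple module with basis $(1,x_1)$.
It is the $A$-module that gives, in \cite{Brothier-Wijesena24}, the Chen module of the cycle $e_2e_1$ with parameter $u^{-1}$.
\end{example}

\subsection{Recovering the centraliser from the core}
Put $N_R:=N\cap R$. It is a left $C$-module that spans $N$ over $\bk(u)$.

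\begin{proposition}\label{prop:recover}
We have $N_RR=R$ and $C=\{f\in K:\ fN_R\subset N_R\}$.
\end{proposition}

\begin{proof}
If $N_R$ were contained in $I$, then it would be stable under the $\partial_i$, and thus zero.
Hence, $R=I+N_R$.
By completeness, any element of $R$ lies in the last term of a chain of submodules $N=W_0\subset W_1\subset\dots\subset W_l$ in which each $W_j/W_{j-1}$ has a type in $\Theta$.
We show by induction that $W_j\cap R\subset N_RR$, the case $j=0$ being clear.
Let $\lambda$ be the type of $W_j/W_{j-1}$ and take $r\in W_j\cap R$.
Subtracting an element of $N_R$ we may assume that $r\in I$.
Then $r\cdot e_i-\lambda_ir\in W_{j-1}\cap R$ for all $i$, and so
$$r\Big(1-\sum_i\lambda_ix_i\Big)=\sum_i(r\cdot e_i-\lambda_ir)x_i\in N_RR.$$
Multiplying on the right by $y_\lambda$ gives $r\in N_RR$.

Now suppose that $f\in K$ satisfies $fN_R\subset N_R$.
Then $fR=fN_RR\subset R$, so the image $c$ of $1\in M$ under $f$ lies in $R$.
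Choose $0\neq q\in\bk[u]$ with $qf\in C$. Then $qc=qf$ commutes with $u$, and so does $c$ because $R$ is a domain.
Hence, $f=c\in C$. The reverse inclusion is clear.
\end{proof}

\subsection{The core at infinity}\label{sec:infinity}
Let $X$ be the smooth projective curve with function field $K$.
For $p\in X$ write $\cO_p\subset K$ for its local ring and $\fm_p$ for the maximal ideal.
Choose nonzero $b_1=u,b_2,\dots,b_s\in C\cap I$ that generate the field $K$ over $\bk$, and put
$$B:=\bk[b_1,\dots,b_s]\subset C.$$
Let $Z\subset X$ be the set of poles of the $b_j$. It is finite and nonempty.
The integral closure $\ti B$ of $B$ in $K$ is the ring of regular functions on $X\setminus Z$, and it is a finite $B$-module.
We do not know yet that $\ti B\subset C$.

A \emph{local lattice} at $p$ is a finitely generated $\cO_p$-submodule of $N$ that spans $N$ over $K$.

\begin{lemma}\label{lem:local}
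At each $p\in Z$ there is an invariant local lattice $N_p$ such that $N_p/\fm_pN_p$ is triangular over $\bk$.
Consequently, there is a chain of invariant local lattices at $p$, indexed by the integers, whose successive quotients are one-dimensional over $\bk$.
\end{lemma}

\begin{proof}
Let $V$ be a frame containing all the $b_j$ and choose $j$ with $b_j^{-1}\in\fm_p$.
By \eqref{eq:action} with $b=b_j$ we have $r\cdot e_i-\partial_ir\in\fm_pV$ for all $r\in V$.
Hence, $\cO_pV$ is invariant and $\cO_pV/\fm_pV$ is a quotient of the triangular module $V$.
Since $N\subset\bk(u)V$, the space $N_p:=N\cap\cO_pV$ is an invariant local lattice.
We have $N\cap\fm_pV=\fm_pN_p$, so $N_p/\fm_pN_p$ embeds in $\cO_pV/\fm_pV$ and is triangular.
To obtain the chain, lift a composition series of $N_p/\fm_pN_p$ and multiply it by the powers of a uniformiser.
\end{proof}

The $e_i$ act by transposition on $N^\vee:=\Hom_K(N,K)$.
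The minimality of $N$ gives the statement dual to Lemma \ref{lem:nondegenerate}.

\begin{lemma}\label{lem:full}
A subspace $U\subset N^\vee$ that has finite dimension over $\bk$ and is stable under the transposes of the $e_i$ is zero.
\end{lemma}

\begin{proof}
Otherwise we may take $U$ nonzero and minimal, so that $S:=\Hom_\bk(U,\bk)$ is a simple right $A$-module.
Evaluation is a nonzero morphism of $K\ot A$-modules
$$\theta:N\to\Hom_\bk(U,K)=K\ot S.$$
By Burnside's theorem every linear endomorphism of $S$ is given by an element of $A$.
Hence, $\theta$ is onto, and for $p\in Z$ we have $\theta(N_p)=\fm_p^j\ot S$ for some integer $j$.
Therefore, $S$ is a quotient of $N_p/\fm_pN_p$ and has some type $\lambda\in\Theta$.
It follows that $N/\ker(\theta)$ is triangular over $\bk(u)$.
Then $\ker(\theta)$ is a complete submodule of $M$ strictly smaller than $N$, which is absurd.
\end{proof}

\section{Classification of centralisers}

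We keep the notation of Section \ref{sec:infinity}.

\subsection{A vanishing theorem}

\begin{definition}
\begin{enumerate}
\item A \emph{lattice} is a $\bk$-subspace $\Ga\subset N$ satisfying $q\Omega\subset\Ga\subset\Omega$ for some nonzero $q\in\ti B$ and some finitely generated $\ti B$-submodule $\Omega$ that spans $N$ over $K$.
\item A lattice $\Ga$ is \emph{admissible} if the subspace
$$\Ga':=\{m\in\Ga:\ m\cdot e_i\in\Ga\text{ for all } i\}$$
has codimension at most one in $\Ga$.
\item A \emph{boundary condition} is a family $D=(D_p)_{p\in Z}$ of invariant local lattices.
\item We write $H^0(\Ga,D)$ and $H^1(\Ga,D)$ for the kernel and cokernel of the diagonal map
$$\Ga\to Q_D:=\bigoplus_{p\in Z}N/D_p,$$
and we put $\chi(\Ga,D):=\dim H^0(\Ga,D)-\dim H^1(\Ga,D)$.
\end{enumerate}
\end{definition}

Suppose that the lattice $\Ga$ is a $\ti B$-module.
Then there is a vector bundle $\cE$ on $X$ with generic fibre $N$, with sections $\Ga$ over the affine curve $X\setminus Z$, and with stalks $D_p$ at the points of $Z$.
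We have $H^j(\Ga,D)=H^j(X,\cE)$.
Every lattice contains one of this kind with finite codimension, so the spaces $H^j(\Ga,D)$ are always finite-dimensional.
Enlarging $\Ga$, or one of the $D_p$, by one dimension increases $\chi$ by one.
Lemma \ref{lem:local} thus implies the following.

\begin{observation}\label{obs:chi}
For any lattice $\Ga$ and any integer $l$ there is a boundary condition $D$ with $\chi(\Ga,D)=l$.
\end{observation}

\begin{proposition}\label{prop:vanishing}
If $\Ga$ is admissible and $\chi(\Ga,D)=0$, then $\Ga\to Q_D$ is bijective.
\end{proposition}

\begin{proof}
Suppose not. Then both $H^0:=H^0(\Ga,D)$ and $H^1:=H^1(\Ga,D)$ are nonzero.
We have $H^0=\Ga\cap\bigcap_pD_p$ and each $D_p$ is invariant.
If $H^0$ were contained in $\Ga'$, then it would be invariant, contradicting Lemma \ref{lem:nondegenerate}.
Admissibility now gives $\Ga=\Ga'+H^0$.
Hence, $\Ga$ and $\Ga'$ have the same image in $Q_D$, and this image is stable under the $e_i$.
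In other words, the sum $Y$ of $\bigoplus_pD_p$ and the diagonal copy of $\Ga$ is an $A$-submodule of $N^Z$.
Note that $N^Z/Y=H^1$.

Fix a nonzero rational differential $\omega$ on $X$.
For $\phi\in N^\vee$ define a linear form on $N^Z$ by
$$\ell_\phi\big((m_p)_p\big):=\sum_{p\in Z}\operatorname{res}_p\big(\phi(m_p)\,\omega\big).$$
The map $\phi\mapsto\ell_\phi$ intertwines the transposes of the $e_i$. It is injective because a nonzero $\phi$ is onto $K$.
Apply Serre duality to the bundle defined by $D$ and by a sublattice of $\Ga$ that is a $\ti B$-module.
It shows that every linear form on $N^Z$ vanishing on $Y$ is of the form $\ell_\phi$.
Therefore,
$$U:=\{\phi\in N^\vee:\ \ell_\phi(Y)=0\}$$
is isomorphic to the dual of $H^1$.
It is nonzero, finite-dimensional over $\bk$ and stable under the transposes of the $e_i$.
This contradicts Lemma \ref{lem:full}.
\end{proof}

\begin{lemma}\label{lem:admissible}
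If $V$ is a frame containing $b_1,\dots,b_s$, then $\Ga_V:=N\cap BV$ is an admissible lattice.
The union of all these $\Ga_V$ is $N_R$.
\end{lemma}

\begin{proof}
The $B$-module $\Ga_V$ is finitely generated because $B$ is Noetherian, and it spans $N$ because $N\subset\bk(u)V$.
Taking $\Omega=\ti B\Ga_V$ and $q\neq0$ with $q\ti B\subset B$ shows that it is a lattice.
Formula \eqref{eq:leibniz} gives $\partial_i(bb_j)=b\,\partial_ib_j$ for $b\in B$, whence $\partial_iB\subset BV$.
By \eqref{eq:leibniz} again, $BV$ is stable under the $\partial_i$.
Hence, $\Ga_V\cap I\subset\Ga_V'$ and $\Ga_V$ is admissible.
The last statement follows from Lemma \ref{lem:frame}.
\end{proof}

\subsection{Normality}

\begin{proposition}\label{prop:normal}
Every admissible lattice is a $\ti B$-module. Consequently, $\ti B\subset C$.
\end{proposition}

\begin{proof}
Let $\Ga$ be admissible with $q\Omega\subset\Ga\subset\Omega$.
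Replacing $q$ by a multiple we may assume that $\Omega\cdot e_i\subset q^{-1}\Omega$ for all $i$.
Consider the Grassmannian of all subspaces $\Delta$ with $q\Omega\subset\Delta\subset\Omega$ and $\dim(\Omega/\Delta)=\dim(\Omega/\Ga)$.
Let $\mathcal Y$ be the subset of admissible ones.

The set $\mathcal Y$ is closed.
Indeed, $\Delta'$ contains $q^2\Omega$, and $\Delta$ is admissible exactly when the map
$$\Delta/q^2\Omega\to(q^{-1}\Omega/\Delta)^n,\quad m\mapsto(m\cdot e_i)_i$$
has rank at most one. These maps form a morphism of vector bundles on the Grassmannian.

The set $\mathcal Y$ is finite.
Indeed, choose $D$ with $\chi(\Ga,D)=0$.
Every $\Delta\in\mathcal Y$ has $\chi(\Delta,D)=0$, and so maps bijectively onto $Q_D$ by Proposition \ref{prop:vanishing}.
Hence, $\Omega=\Delta\oplus H^0(\Omega,D)$.
The complements of a fixed subspace of $\Omega/q\Omega$ form an affine chart of the Grassmannian.
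Thus, $\mathcal Y$ is a projective variety inside an affine one, and is finite.

The group $(\ti B/q\ti B)^\times$ acts on the Grassmannian, and we claim that it preserves $\mathcal Y$.
Take $h\in\ti B$ invertible modulo $q$ and $\Delta\in\mathcal Y$.
Since $q\Omega=hq\Omega+q^2\Omega$, the image of $\Delta$ is
$$\Delta_h:=h\Delta+q\Omega=h\Delta+q^2\Omega.$$
Now $(\Delta_h)'$ contains $h\Delta'+q^2\Omega$, which has codimension at most one in $\Delta_h$. This proves the claim.

This group is a dense open subset of the vector space $\ti B/q\ti B$.
It is therefore connected, so it fixes each point of the finite set $\mathcal Y$, and it spans $\ti B/q\ti B$.
We deduce that $\ti B\Ga\subset\Ga$.

Finally, Lemma \ref{lem:admissible} gives $\ti BN_R\subset N_R$, and so $\ti B\subset C$ by Proposition \ref{prop:recover}.
\end{proof}

\subsection{Rationality}

\begin{proposition}\label{prop:genus}
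The curve $X$ has genus zero.
\end{proposition}

\begin{proof}
Let $d:=\dim_KN\geq1$.
Take an admissible lattice $\Ga$, which is a $\ti B$-module by Proposition \ref{prop:normal}, and a boundary condition $D$ with $\chi(\Ga,D)=d$.
Let $\cE$ be the associated vector bundle. It has rank $d$, so $\chi(\cE(-p))=0$ for all $p\in X$.

We claim that $\cE(-p)$ is also given by an admissible lattice and a boundary condition.
If $p\in Z$, then we keep $\Ga$ and replace $D_p$ by $\fm_pD_p$.
Otherwise $p$ corresponds to a maximal ideal $\fp$ of $\ti B$, and we keep $D$ and replace $\Ga$ by $\fp\Ga$.
Since the $e_i$ are $K$-linear, $\Ga'$ is a $\ti B$-module and $\fp\Ga'\subset(\fp\Ga)'$.
Since $\fp$ is invertible, $\fp\Ga/\fp\Ga'$ has the same dimension as $\Ga/\Ga'$. Hence, $\fp\Ga$ is admissible.

By Proposition \ref{prop:vanishing} the bundle $\cE(-p)$ has no cohomology.
This means that evaluation at $p$ is an isomorphism from $H^0(X,\cE)$ onto the fibre of $\cE$.
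As this holds for every $p$, the bundle $\cE$ is trivial.
Writing $\gamma$ for the genus we obtain $d=\chi(\cE)=d(1-\gamma)$, and so $\gamma=0$.
\end{proof}

\begin{theorem}\label{theo:theta}
There are $v\in R\setminus\bk$ and a set $T\subset\bk$ such that
$$C=\bk\big[v,\ (v-\mu)^{-1}:\ \mu\in T\big].$$
\end{theorem}

\begin{proof}
By Proposition \ref{prop:genus} there is $v\in K$ whose only pole is a simple pole at a point of $Z$.
Then $K=\bk(v)$ and $\bk[v]\subset\ti B\subset C\subset\bk(v)$.
If $a/b\in C$ with $a,b\in\bk[v]$ coprime, then $1/b\in C$ by B\'ezout's identity.
Hence, $C$ is generated by $v$ and those $(v-\mu)^{-1}$ that it contains.
\end{proof}

\subsection{Free groups over arbitrary fields}\label{sec:free}
We now drop the assumption on the field.
Recall that a free group $F$ has a bi-invariant total order. Comparing extreme terms shows that the units of $\bk F$ are the nonzero multiples of group elements.

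\begin{theorem}\label{theo:free}
Let $\bk$ be a field, $F$ a free group and $C$ the centraliser of $u\in\bk F\setminus\bk$.
If $u$ is supported in a cyclic subgroup, then $C=\bk[g,g^{-1}]$ for some $g\in F$.
Otherwise $C=\bk[v]$ for some $v\in\bk F$.
\end{theorem}

\begin{proof}
It suffices to prove that $C$ has one of the two forms.
Indeed, the first form forces $u$ to be supported in a cyclic subgroup. Conversely, for such $u$ the ring $C$ has a nonscalar unit, which excludes the second form.

Assume first that $F$ has finite rank, and let $\bar\bk$ be an algebraic closure of $\bk$.
The centraliser of $u$ in $\bar\bk F$ is $\bar C:=\bar\bk\ot C$.
By Example \ref{ex:magnus} it is described by Theorem \ref{theo:theta}, with some $v$ and $T$.

Suppose that there is $\mu\in T$.
Then $v-\mu$ is a multiple of some $g\in F\setminus\{1\}$, and no other $v-\mu'$ is a unit.
Hence, $\bar C=\bar\bk[g,g^{-1}]$ and $C=\bk[g,g^{-1}]$.

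Suppose that $T$ is empty. Then $\bar C=\bar\bk[v]$ and we may assume that $\ve(v)=0$.
Order $F$ so that the largest element $h$ of the support of $v$ satisfies $h>1$.
For a polynomial of degree $l$ in $v$, the largest element of the support is $h^l$.
Hence, the elements of $\bar C$ with augmentation zero whose support is contained in that of $v$ form the line $\bar\bk v$.
This line is defined by linear equations over $\bk$, so after rescaling $v\in\bk F$.
The inclusion $\bk[v]\subset C$ becomes an equality over $\bar\bk$, and so it is one.

In general, $u$ is supported in a free factor $F_0$ of finite rank.
Let $F_1$ be a free factor of finite rank having $F_0$ as a free factor, and let $C_j$ be the centraliser of $u$ in $\bk F_j$.
A retraction $F_1\to F_0$ induces a retraction $C_1\to C_0$.
Its kernel has infinite codimension, while all nonzero ideals of $C_1$ have finite codimension by the above.
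Hence, $C_1=C_0$ for all such $F_1$, and $C=C_0$.
\end{proof}

\section{Extending to hyperbolic groups}

\subsection{Surface groups}
A group is \emph{fully residually free} if each of its finite subsets is mapped injectively by some morphism to a free group.
Closed orientable surface groups of genus at least two have this property \cite{Baumslag62}.

\begin{corollary}\label{cor:surface}
Let $\bk$ be a field and $G$ a fully residually free hyperbolic group.
Every finitely generated commutative subalgebra $B\subset\bk G$ embeds in $\bk[t,t^{-1}]$.
\end{corollary}

\begin{proof}
The group $G$ embeds in a product of free groups, so it has a bi-invariant order and $B$ is a domain.
Call \emph{leading element} the largest element of the support of a nonzero element of $B$.
Leading elements commute pairwise.
Since $G$ is torsion-free and hyperbolic they lie in a cyclic subgroup, which is undistorted.
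Hence, the polynomials of degree at most $l$ in the generators of $B$ have $O(l)$ possible leading elements, and span a space of dimension $O(l)$.
Thus, $B$ has Krull dimension at most one and its nonzero ideals have finite codimension.

We may assume that there is $b\in B\setminus\bk$.
Choose a morphism $\phi$ from $G$ to a free group such that $\phi(b)$ is not a scalar.
By Theorem \ref{theo:free}, $\phi(B)$ embeds in $\bk[t,t^{-1}]$.
It contains a nonscalar element and so is infinite-dimensional. Hence, $\phi$ is injective on $B$.
\end{proof}

\subsection{A Gauss lemma}

\begin{center}
{\bf In the rest of this section $\bk$ is algebraically closed.}
\end{center}

We now write $R$ for any $\bk$-algebra equipped with an algebra morphism $\ve:R\to\bk$.
For a field $E\supset\bk$ put $R_E:=E\ot R$. We assume the following for every such $E$.
\begin{itemize}
\item[(F)] The ring $R_E$ is a domain, and $yR_E+zR_E$ is a principal right ideal whenever $yR_E\cap zR_E\neq0$.
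\end{itemize}
In Cohn's terminology $R_E$ is a $2$-fir \cite{Cohn06}.
By induction, finitely many commuting elements of $R_E$ generate a principal right ideal.

Fix a basis of $R$ over $\bk$, so that the elements of $R_E$ have \emph{coordinates} in $E$.
Given a valuation $\nu$ of $E$ that is trivial on $\bk$, write $\nu(y)$ for the least valuation of a coordinate of $y\in R_E$.

\begin{lemma}\label{lem:gauss}
Let $y,z\in R_E$ be nonzero.
\begin{enumerate}
\item We have $\nu(yz)=\nu(y)+\nu(z)$.
\item Suppose that $yz\in R_{E_0}$ for a subfield $E_0\supset\bk$, and that one coordinate of $y$ equals $1$. Then all the coordinates of $y$ are algebraic over $E_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (1).
Rescale so that $\nu(y)=\nu(z)=0$, and use that $R_\kappa$ is a domain for the residue field $\kappa$ of $\nu$.

Proof of (2).
Consider the product of a coordinate of $y$ and a coordinate of $z$.
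By (1) it has nonnegative value under every valuation that is trivial on $E_0$. It is thus algebraic over $E_0$.
The coordinates of $y$ are ratios of such products.
\end{proof}

\subsection{Commuting elements}

\begin{theorem}\label{theo:fir}
Let $R$ satisfy \textup{(F)} and let $B\neq\bk$ be a finitely generated commutative subalgebra.
Then $B$ lies in a subalgebra of $R$ that is a localisation of $\bk[v]$ for some $v\in R$.
\end{theorem}

\begin{proof}
Let $K$ be the fraction field of $B$ and $M:=K\ot_BR\supset R$.
Take nonscalar generators $b_1,\dots,b_s$ of $B$, and write $\beta_j$ for $b_j$ viewed as a scalar in $K$.
Each $\beta_j$ is transcendental over $\bk$.
The kernel $J$ of $R_K\to M$ is the right ideal generated by the commuting elements $b_j-\beta_j$.
Hence, $J=wR_K$ for some $w$ having a coordinate equal to $1$.

\emph{Step 1: dimension.}
If $w$ were in $R$, then $b_1-\beta_1\in K\ot wR$ would give $1\in wR$ and $M=0$.
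Hence, some coordinate $\xi$ of $w$ is transcendental over $\bk$.
By Lemma \ref{lem:gauss} it is algebraic over each $\bk(\beta_j)$, so each $\beta_j$ is algebraic over $\bk(\xi)$.
Thus, $K$ is the function field of a smooth projective curve $X$, and the coordinates of $w$ define a nonconstant morphism from $X$ to a projective space.
The integral closure $\ti B\subset K$ of $B$ is the ring of regular functions on $X\setminus Z$ for a finite nonempty set $Z$.

\emph{Step 2: normality.}
Choose $0\neq q\in B$ with $q\ti B\subset B$.
Multiplication by $q$ identifies $\ti BR\subset M$ with a right ideal of $R$ generated by finitely many commuting elements.
Hence, $\ti BR$ is a free right $R$-module on one generator $\sigma$.
Write $1=\sigma y$ with $y\in R$, and define an injective algebra morphism $\psi:\ti B\to R$ by $f\sigma=\sigma\psi(f)$.
Since $q\sigma\in R=\sigma yR$, the element $a:=\psi(q)$ lies in $yR$.

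Fix $f\in\ti B$. Let $E:=\bk(\tau)$ for an indeterminate $\tau$ and put $z:=\psi(f)-\tau$.
The nonzero element $za=az$ lies in $zyR_E\cap aR_E$. Hence,
$$zyR_E+aR_E=w_1R_E$$
for some $w_1$.
As $w_1$ is a left factor of $a\in R$, Lemma \ref{lem:gauss} allows us to take $w_1\in R$.
Then $\psi(f)y-\tau y\in E\ot w_1R$ implies that $y\in w_1R$.
Therefore, the subspace $Y:=yR_E/aR_E$ of $R_E/aR_E$ satisfies $Y\subset zY$.

The finite-dimensional $E$-algebra $E\ot(\ti B/q\ti B)$ acts on the left of $R_E/aR_E$ through $\psi$.
In this algebra $f-\tau$ is invertible, and so it is a polynomial in its inverse.
The inverse preserves $Y$, and we deduce that $zY\subset Y$.
This gives $\psi(f)y\in yR_E\cap R=yR$, and so $f$ sends $1=\sigma y$ to $\sigma\psi(f)y\in R$.
Hence, applying the elements of $\ti B$ to $1\in M$ defines an algebra embedding $\iota:\ti B\to R$ that extends the inclusion of $B$.

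\emph{Step 3: genus.}
For $p\in X$ let $\nu_p$ be its valuation, and let $w_p$ be a scalar multiple of $w$ with $\nu_p(w_p)=0$.
We extend $\ve$ to a morphism $R_K\to K$.
If $r\in J$ and $\nu_p(r)\geq0$, then $r=w_pr'$ with $\nu_p(r')\geq0$ by Lemma \ref{lem:gauss}. Hence,
\begin{equation}\label{eq:order}
0\leq\nu_p(\ve(w_p))\leq\nu_p(\ve(r)).
\end{equation}
For $f\in\ti B$ the element $r_f:=1\ot\iota(f)-f\ot1$ lies in $J$.
We have $\ve(r_f)=f(p_0)-f$, where $p_0\in X\setminus Z$ is the point defined by $\ve\circ\iota$.

If $p\in Z$, apply \eqref{eq:order} to $f^{-1}r_f$ where $f$ has a pole at $p$.
If $p\notin Z$ and $p\neq p_0$, apply it to $r_f$ where $f(p)\neq f(p_0)$.
In both cases $\nu_p(\ve(w_p))=0$.
If $p=p_0$, apply it to $r_f$ where $f$ has a simple zero at $p_0$, to get $\nu_p(\ve(w_p))\leq1$.
Thus, the nonconstant morphism of Step 1 pulls back the hyperplane $\ker(\ve)$ to a divisor of degree at most one.
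This forces $X$ to be a projective line, so $\ti B$ is a localisation of a polynomial ring in one variable.
\end{proof}

We use the following theorem of Delzant and of Avramidi--Delzant \cite{Delzant97,Avramidi-Delzant23}.
There is a constant $c_0$ such that, for every $\delta>0$, every field $E$, and every group $G$ acting isometrically on a geodesic $\delta$-hyperbolic space with all displacements of nontrivial elements larger than $c_0\delta$:
\begin{itemize}
\item $EG$ is a domain whose units are the nonzero multiples of group elements; and
\item every right ideal of $EG$ generated by two elements is a free module.
\end{itemize}
This applies to closed hyperbolic manifolds of large injectivity radius, and to a finite index subgroup of any residually finite hyperbolic group.

\begin{corollary}\label{cor:hyp}
For such a group $G$, every finitely generated commutative subalgebra of $\bk G$ is contained in some $\bk[v]$ with $v\in\bk G$ or in some $\bk[g,g^{-1}]$ with $g\in G$.
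\end{corollary}

\begin{proof}
We check (F) for $R=\bk G$. Take nonzero $y,z\in R_E$.
The surjection $yR_E\oplus zR_E\to yR_E+zR_E$ splits, so its kernel $yR_E\cap zR_E$ is generated by two elements and is free.
Free modules have a well-defined rank thanks to the augmentation, and the ranks of the sum and of the intersection add up to two.
Hence, the sum is principal when the intersection is nonzero.
Now apply Theorem \ref{theo:fir}, and use the description of the units as in the proof of Theorem \ref{theo:free}.
\end{proof}

\section{Comparison with earlier work}

\subsection{Work of Brothier and Wijesena}
Complete submodules, the existence of a smallest one by intersection, and its functoriality are taken from \cite[Section 2]{Brothier-Wijesena24}.
The corresponding parts of Proposition \ref{prop:core} follow their arguments, and Lemmas \ref{lem:nondegenerate} and \ref{lem:full} play the roles of their nondegeneracy and fullness.
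We make two changes.
Triangular quotients replace nilpotent ones, in order to handle inverses.
We also work over a function field, so that the core is a family of finite-dimensional modules over a curve.

\subsection{Leavitt modules and Fox derivatives}
The use of Fox derivatives to attach finite-dimensional modules to torsion modules over a free group algebra goes back to the theory of boundary links. Farber's minimal lattice of a link module is an earlier form of the core \cite{Farber91}.
The connection with Leavitt algebras is developed in \cite{Ara-Dicks07,Ara-Brustenga10}, and \'Anh and Mantese apply it to the factorisation of noncommutative polynomials \cite{Anh-Mantese24}.
Studying a commutative algebra of operators through a sheaf without cohomology on its spectral curve is the method of Krichever and Mumford for differential operators \cite{Mumford78}.

\subsection{Centralisers}
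For free group algebras, the commutativity, dimension and normality of centralisers were known \cite{Bergman78,Miasnikov18}. We have reproved them through the core.
What is new in Theorem \ref{letterthm:free} is the rationality of the curve, and with it the existence of a single generator.
Taking $\Theta=\{0\}$ in Theorem \ref{letterthm:theta} recovers Bergman's theorem over algebraically closed fields, without the weak algorithm or periodic words.

The first two steps in the proof of Theorem \ref{theo:fir} are variants of arguments of Bergman and Cohn on centralisers and factor lattices in $2$-firs \cite{Bergman69,Cohn06}. The third step replaces the periodic words.
Right ideals in free group algebras are free \cite{Lewin69,Cohn06}, so Theorem \ref{theo:fir} also gives a second proof that the curves in Theorem \ref{letterthm:free} are rational.
For hyperbolic groups our results concern finitely generated commutative subalgebras, and we do not describe whole centralisers.

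\end{document}
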